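\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
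\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Theta divisors and quaternion algebras]
{Theta divisors, quaternion algebras and algebraic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct algebraic cycles which induce the Jacquet-Langlands
correspondence over global function fields of odd characteristic.
They give explicit isogenies between modular Jacobians, and new cases
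of the Tate conjecture for moduli of shtukas.
\end{abstract}

\maketitle

\section{Introduction}

Let $X^d$ be the Shimura curve over $\Q$ of discriminant $d>1$. Ribet
\cite{Ribet80} proved that its Jacobian is isogenous to the new part
of $J_0(d)$. Thus, the Jacquet-Langlands correspondence is induced by
some divisor on $X_0(d)\times X^d$. The proof compares Tate modules
and does not say what this divisor is; cf. \cite{Helm}. For
quaternionic Shimura varieties of higher dimension, even the existence
of such a cycle is an open case of the Tate conjecture. Ichino and
Prasanna \cite{IP} have realized the correspondence by Hodge classes.

\vspace{0.1in}

In this paper we construct the cycles over function fields, for curves
and in every even dimension.

Let $q$ be odd. Let $C$ be a smooth, projective, geometrically
connected curve over $\F_q$, with function field $F$ and adele ring
$\A$. Let $D$ be a quaternion division algebra over $F$, ramified at
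the set of places $R$.

Suppose first that $F=\F_q(T)$ and $\infty\notin R$. Put $A=\F_q[T]$,
let $\fr\in A$ be the discriminant of $D$, and let $\G$ be the unit
group of a maximal $A$-order $\La\subset D$. Papikian \cite{PapTrees}
studied the quotient of the Bruhat-Tits tree $\cT$ by $\G$, which is
the dual graph at $\infty$ of the modular curve $X^R=\G\bs\Omega$ of
$\cD$-elliptic sheaves. By Zarhin's isogeny theorem, the Jacobian
$J^R$ of $X^R$ is isogenous to the new part of the Drinfeld modular
Jacobian $J_0(\fr)$. The problem of making this isogeny explicit is
taken up in \cite{PapJL} and \cite{PW}, where its kernel is studied at
special levels. We attach to each edge $y$ of $\cT$ a divisor on
$X_0(\fr)\times X^R$, and compute the homomorphism $\rho_y$ which it
induces. The character groups of the two Jacobians at $\infty$ consist
of harmonic cochains on $\cT$, and for a $\G$-invariant cochain
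$\beta$ the Fourier coefficients of $\rho_y^*\beta$ are
$$
a_m(\rho_y^*\beta)=(T_m\beta)(y)
$$
(Theorem \ref{thmEichler}). In other words, the divisor induces
Eichler's theta map. A linear combination of the $\rho_y$ is a
Jacquet-Langlands isogeny (Corollary \ref{corIsog}). Zarhin's theorem
is not used.

Now let $F$ be arbitrary and let $r$ be even. The moduli of shtukas
with $r$ legs for $\GL_2$ and for $D^\times$ have dimension $r$, and
the Jacquet-Langlands correspondence gives Tate classes of codimension
$r$ on their product. No isogeny theorem is available here. We prove
that these classes are algebraic for every cuspidal representation
whose Galois representation stays irreducible on open subgroups
(Theorem \ref{thmTate}). If the representation has a Steinberg
component, the same holds for any two quaternion algebras (Corollary
\ref{corTwo}).

\vspace{0.1in}

Both results come from one construction. If $E$ is a shtuka of rank
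$2$ and $E'$ is a quaternionic shtuka with the same determinant, then
$\mathcal{H}om(E,E')$ is a symplectic bundle of rank $8$. The loci
where its self-dual lattices have a non-zero global section are theta
divisors. For curves, these divisors break into two halves, and the
differences of the halves are the correspondences we want. In general
the halves are replaced by pieces of an Euler class. In
$\S$\ref{SecLag} we construct the pieces on a variety of Lagrangian
subspaces and relate them to the Weil representation of a finite
symplectic group. In $\S$\ref{SecCycle} we pull them back, and obtain
a cycle whose local degrees at the trivial shtukas are the values of
Shimizu's theta kernel (Theorem \ref{thmMain}).

Several ideas are borrowed. The relation between theta functions and
square roots of the determinant of cohomology is due to Lysenko
\cite{Lysenko}. The varieties of $\S$\ref{SecLag} are symplectic
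versions of Drinfeld's toy shtukas \cite{Ding}. We study them with the
oriented Lagrangians of \cite{GH} and Howe's notion of rank
\cite{GHowe}. The cycles of trivial shtukas are V. Lafforgue's
creation operators \cite{VL}. That theta sheaves should give cycles on
moduli of shtukas is suggested by the work of Feng, Yun and Zhang
\cite{FYZ}. The Jacquet-Langlands correspondences of Xiao and Zhu
\cite{XZ} are of a different kind, since they live on special fibres.

\section{Preliminaries}

Let $k$ be an algebraic closure of $\F_q$, and let $\tau$ denote the
$q$-Frobenius. Fix a prime $\ell\nmid q$ and an isomorphism
$\Ql\cong\mathbb C$. Functions, cohomology and Chow groups have
coefficients in $\Ql$. Fix a non-trivial character $\psi$ of $\F_q$
and a non-square $\xi\in\F_q$. Let $\chi$ be the quadratic character
of $\F_q^\times$.

\subsection{Quadratic bundles}\label{SecEuler}
Let $\cN$ be a vector bundle of rank $2r$ on a regular $k$-scheme,
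with a non-degenerate quadratic form. In each fibre the isotropic
subspaces of dimension $r$ form two families. The families form an
\'etale double cover of the base, which is also the cover of square
roots of the discriminant. An \textit{orientation} is a section of
this cover. Given one, let $p$ be the projection from the bundle of
isotropic subspaces $I$ of the chosen family. The \textit{Euler class}
$e(\cN)\in\CH^r$ is characterized by $p^*e(\cN)=c_r(\cN/I)$. It
changes sign with the orientation; see \cite{EG}.

\subsection{Weil representations}\label{SecWeil}
Let $V=V_1\oplus V_2$ be a symplectic space of dimension $2N$ over
$\F_q$, with $V_1$, $V_2$ Lagrangian. For a Lagrangian $L$, let
$\pr(L)$ be its projection to $V_1$, and put
$Q_L(x)=\frac12\langle x,y\rangle$ if $x+y\in L$, $x\in V_1$,
$y\in V_2$. The Lagrangians transversal to $V_2$ form the \textit{big
cell}. They are indexed by quadratic forms on $V_1$, and we write
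$L_S$ for the one with $Q_L=S$. Let $u_S\in\Sp(V)$ be the element
which fixes $V_2$ pointwise and sends $V_1$ to $L_S$.

A \textit{marking} of $L$ is a generator $o$ of $\det L$ modulo
squares. Fix a generator of $\det V_1$. Since $V_1/\pr(L)$ is dual to
$L\cap V_2$, we have
\begin{equation}\label{eqSt}
\det L\cong\det V_1\otimes\det(L\cap V_2)^{\otimes2},
\end{equation}
which gives a standard marking $o_\st$. Let $\cF$ be the space of
functions on marked Lagrangians such that $f(L,co)=\chi(c)f(L,o)$. As
a representation of $\Sp(V)$, it is induced from the character
$\chi\circ\det$ of the stabilizer $P$ of $V_1$.

The Heisenberg group of $V$ and the group $\Sp(V)$ act on functions
$\phi$ on $V_1$ by the Weil representation $\omega_V$ \cite{Ger}. An
element $a\in\GL(V_1)$ sends $\phi$ to $\chi(\det a)\phi(a^{-1}x)$,
and $u_S$ multiplies $\phi$ by $\psi(-S(x))$. Each Lagrangian, viewed
as a subgroup of the Heisenberg group, fixes a unique linear form up
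to a scalar. For $V_1$ this is $\phi\mapsto\sum\phi(x)$, and $P$ acts
on it by $\chi\circ\det$. Hence
$$
f_\phi(\gamma(V_1,o_\st))=\sum_x(\omega_V(\gamma)^{-1}\phi)(x),
\qquad\gamma\in\Sp(V),
$$
defines an equivariant map $\phi\mapsto f_\phi$ to $\cF$.

\begin{lem}\label{lemCell}
There are non-zero constants $c_j$, with $c_0=1$, such that
$$
f_\phi(L,o_\st)=c_j\sum_{x\in\pr(L)}\phi(x)\psi(Q_L(x)),\qquad
j=\dim(L\cap V_2).
$$
\end{lem}
\begin{proof}
The left side and the sum are non-zero linear forms fixed by $L$, so
they are proportional. The ratio does not change under $\GL(V_1)$ and
the $u_S$, and these act transitively on the $L$ with a given $j$.
\end{proof}

Next, fix a separating element $T\in F$, and put
$\psi_\A(a)=\psi(\Res\,a\,dT)$, where $\Res$ is the sum of the traces
of the local residues. Let $D^1$ be the norm one group of $D$, and let
$G=\SL_2\times D^1$. The group $G(\A)$ acts on Schwartz functions on
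$D(\A)$ by the adelic Weil representation $\omega$. For
\begin{equation}\label{eqBorel}
b=\left(\begin{pmatrix}1&u\\0&1\end{pmatrix}
\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\ h\right)
\end{equation}
one has
$\omega(b)\phi(x)=|a|^2\psi_\A(u\Nr(x))\phi(h^{-1}xa)$. The
\textit{theta kernel} $\theta_\phi(b)=\sum_{x\in D}\omega(b)\phi(x)$
is a function on $G(F)\bs G(\A)$.

\begin{thm}\label{thmShimizu}
Let $\pi'$ be the transfer to $D^\times(\A)$ of a cuspidal
representation $\pi$ of $\GL_2(\A)$. For $f'\in\pi'$, the function
$g\mapsto\int_{D^1(F)\bs D^1(\A)}\theta_\phi(g,h)f'(h)\,dh$ is the
restriction to $\SL_2(\A)$ of a form in $\pi$.
\end{thm}
\begin{proof}
See \cite{Shimizu}; cf. also \cite{CW}.
\end{proof}

\subsection{Shtukas}\label{SecSht}
Let $\cD$ be a maximal $\cO_C$-order in $D$, with adelic completion
$\widehat\cD$. Let $\cO=k[[\varpi]]$, with fraction field $K$. We fix
an effective divisor $\fm$ on $C$ whose support contains $R$, and
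\textit{legs} $x_1,\dots,x_r\in C(\cO)$. Two cases will be treated
together.

\begin{itemize}
\item \textit{The curve case.} Here $r=1$, $F=\F_q(T)$, and $\infty$
is not in $\fm$. Put $t=1/T$. The leg is $t=\varpi$. We identify
$\cD_\infty$ with $\mathbb M_2(\cO_\infty)$. Let $\cI$ be the order of
matrices which are upper triangular modulo $t$, and let $\fP=\Pi\cI$,
$\Pi=\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$, be
its radical.
\item \textit{The even case.} Here $r\geq2$ is even and $\fm$ contains
the zeros and poles of $dT$. Over $K$ the legs form a generic point of
$C_k^r$. The legs $x_{2i-1}$ and $x_{2i}$ agree modulo $\varpi$ but
not modulo $\varpi^2$. Their reductions $\bar x_{2i}$ are distinct and
lie outside $\fm$.
\end{itemize}

A \textit{bundle} will be either a vector bundle $E$ of rank $2$, or a
locally free right $\cD$-module $E'$ of rank $1$. In the curve case it
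also carries an Iwahori structure at $\infty$, i.e., it extends to a
chain $(E^j)$ with equal steps and $E^{j+2}=E^j(\infty)$. A
\textit{modification} at a leg is an inclusion whose cokernel lies on
the leg and is locally free over the base, of rank $1$ for $E$ and $2$
for $E'$. In the even case a \textit{path} is a sequence
$$
E_0\subset E_1\supset E_2\subset\cdots\supset E_r
$$
of modifications at $x_1,\dots,x_r$. In the curve case it is a
compatible system of modifications $E_1^j\subset E_0^{j+1}$ at $x_1$.
A path over $k$ is \textit{trivial} if $E_{2i}=E_0$ for all $i$ (resp.
$E_1=E_0$). A \textit{shtuka} of level $\fm$ is a path with an
isomorphism $\tau^*E_0\cong E_r$ and a compatible trivialization along
$\fm$. In the curve case these are the elliptic and $\cD$-elliptic
sheaves.

The determinant, or reduced norm, of a shtuka is a shtuka of rank $1$
and level $\fm$. The latter form a scheme \'etale over $\cO$, whose
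special fibre contains the trivial object. Let $\cA$ be its lift to
$\cO$. Let $\cX$ and $\cX'$ be the open and closed substacks of the
two moduli stacks on which the determinant is $\cA$.

Let $\cK\subset G(\A)$ be the stabilizer of the standard bundles, so
that $\cK$ is Iwahori at $\infty$ in the curve case, and let
$\cK(\fm)$ be its principal congruence subgroup. By Lang's theorem,
the pairs of shtukas with trivial paths form a disjoint union of
substacks
$$
B_b\subset\cS:=\cX\times_\cO\cX',\qquad b\in G(F)\bs G(\A)/\cK(\fm).
$$
Up to a finite group of automorphisms, $B_b$ is
$B=(\P^1\times\P^1)^{r/2}$ in the even case, and a point in the curve
case.

In the even case $\cX$ and $\cX'$ are smooth Deligne-Mumford stacks of
relative dimension $r$ \cite{Var}, \cite{Lau}. In the curve case they
are semi-stable curves, and $\cX'$ is proper. Their formal completions
are the quotients of Drinfeld's formal scheme $\widehat\Omega$ by the
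principal congruence subgroups $\G(\fm)\subset\SL_2(A)$ and
$\G'(\fm)\subset\G$, and the nodes are the shtukas with trivial path
\cite{BS}, \cite{Hartl}. After trivializing $E_0$ at $\infty$, the
paths near a trivial one are
\begin{equation}\label{eqChart}
E_1=(1+Z)E_0,\qquad
Z=\begin{pmatrix}0&z_1/t\\z_0&0\end{pmatrix},\qquad z_0z_1=\varpi,
\end{equation}
and $z_0,z_1$ are \'etale coordinates at the node. We write $Z'$,
$z_0'$, $z_1'$ for $E'$.

Finally, let $\fB$ be the stack over $\F_q$ of pairs $(E,E')$ with
trivialized determinants. It is smooth, and
$\fB(\F_q)=G(F)\bs G(\A)/\cK$.

\begin{lem}\label{lemSC}
Over an algebraically closed field, $\fB$ and its two factors are
connected and have no non-trivial \'etale double covers.
\end{lem}
\begin{proof}
By \cite[Thms. 1--3]{Heinloth}, each factor is covered by a connected
affine Grassmannian and has torsion-free Picard group. In particular,
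its global functions are constant. Now use the Kummer sequence and the
K\"unneth formula.
\end{proof}

\section{Lagrangian subspaces}\label{SecLag}

Let $V$ be as in $\S$\ref{SecWeil}, with $N\geq3r$. Let $Y$ be the
variety of Lagrangians $L\subset V\otimes k$ such that
$\cN:=L/(L\cap\tau L)$ has dimension at most $2r$. It contains the
rational Lagrangians. Let $Y^\circ$ be the open subset where the
dimension is $2r$. On $Y^\circ$ the bundle $\tau L/(L\cap\tau L)$ is
dual to $\cN$, and $\det\tau L=(\det L)^q$. Hence the square of
$$
(\det L)^{(q-1)/2}\otimes\det\cN
$$
is trivialized. This defines an $\Sp(V)$-equivariant \'etale double
cover $\widetilde Y\to Y^\circ$. Let $\iota:\widetilde Y\to Y$ be the
natural map. A class on $\widetilde Y$ is \textit{odd} if the covering
involution changes its sign. The \textit{germ} of a class in
$H^{2r}(\widetilde Y,\Ql(r))$ at $L\in Y$ is its image in
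$(R^{2r}\iota_*\Ql(r))_L$.

On the big cell, $\cN$ is the quotient of $V_1\otimes k$ by the
radical of $\Delta=\tau S-S$. The fixed generator of $\det V_1$
identifies $\widetilde Y$ with the orientation cover of
$(\cN,\Delta)$. Let $\widetilde Y_0$ be the part of $\widetilde Y$
over the big cell, and let $e\in\CH^r(\widetilde Y_0)$ be the Euler
class. The Lang map $S\mapsto\Delta$ makes $\widetilde Y_0$ an \'etale
Galois cover, with group $\{u_S\}$, of the variety $\Sigma$ of
oriented quadratic forms of rank $2r$. In particular, $\widetilde Y$
is smooth.

\begin{lem}\label{lemGerm}\hfill
\begin{enumerate}
\item At a rational point of the big cell, the odd germs form a line,
spanned by the germ of $e$.
\item Every character of $\{u_S\}$ which occurs in
$H^{2r}(\widetilde Y_0)$ has the form $S\mapsto\psi(cS(x))$, with
$c\in\F_q$ and $x\in V_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H=\Hom(V_1\otimes k,k^{2r})$. Pulling back the standard form on
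$k^{2r}$ identifies $\Sigma$ with the quotient by $\SO_{2r}$ of the
set of surjections in $H$. The complement of this set has codimension
$N-2r+1\geq r+1$. So in degrees up to $2r$ we may replace $\Sigma$ by
the stack $[H/\SO_{2r}]$.

Since the Lang map is \'etale, the germs in (1) can be computed at the
vertex of the cone of forms of rank at most $2r$. By homogeneity, they
form the group $H^{2r}(\Sigma)=H^{2r}(B\SO_{2r})$. Its odd part is
spanned by the Euler class.

A character of $\{u_S\}$ is $S\mapsto\psi(\langle\eta,S\rangle)$ for
some $\eta\in\mathrm{Sym}^2V_1$. The corresponding local system on
$\Sigma$ pulls back to the Artin-Schreier sheaf of a quadratic form on
$H$ of rank $2r\cdot\mathrm{rank}(\eta)$. The cohomology of that sheaf
is concentrated in degree $2r\cdot\mathrm{rank}(\eta)$, so its
equivariant cohomology vanishes in lower degrees. Hence only $\eta$ of
rank at most $1$ contribute to $H^{2r}$.
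\end{proof}

The group $P$ acts on the line of odd germs at $V_1$ by a character,
which is trivial on the unipotent radical because $N\geq2$. An element
$a\in\GL(V_1)$ multiplies the generator of $(\det V_1)^{(q-1)/2}$ by
$\chi(\det a)$, so the character is $\chi\circ\det$. We can therefore
transport the germ of $e$ by $\Sp(V)$, and obtain a generator
$e_{L,o}$ of the odd germs at each marked rational Lagrangian. It
satisfies $e_{L,co}=\chi(c)e_{L,o}$, and $e_{L_S,o_\st}$ is the germ
of $e$. For an odd class $z\in H^{2r}(\widetilde Y,\Ql(r))$, write its
germ at $L$ as $f_z(L,o)e_{L,o}$. Then $z\mapsto f_z$ is an
equivariant map to $\cF$.

\begin{thm}\label{thmToy}
For every function $\phi$ on $V_1$ there is an odd cycle
$z\in\CH^r(\widetilde Y)$ with $f_z=f_\phi$.
\end{thm}
\begin{proof}
Let $\cF_1$ be the space of $f\in\cF$ all of whose translates restrict
on the big cell to linear combinations of the functions $\psi(cS(x))$.
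By Lemma \ref{lemGerm}, it contains every $f_z$. By Lemma
\ref{lemCell}, it contains the space $\cW$ of all $f_\phi$, and also
the space $\cW'$ defined in the same way from the character
$\psi(\xi\,\cdot)$.

We claim that $\cF_1$ has length at most $2$. By Frobenius
reciprocity, each irreducible summand contains a vector on which $P$
acts by $\chi\circ\det$. Such a vector $f$ is determined by its
restriction to the big cell, since every $P$-orbit meets the big cell.
The restriction is $\GL(V_1)$-invariant, so
$$
f(L_S,o_\st)=a_0+a_1\sum_x\psi(S(x))+a_2\sum_x\psi(\xi S(x)).
$$
If $S$ has rank $1$, a transvection in $P$ sends $(L_S,o_\st)$ to
$(L_{\xi S},\xi^{-1}o_\st)$; in a symplectic plane it fixes $(1,0)$
and sends $(1,c)$ to $\xi^{-1}(1,\xi c)$. Hence $f$ changes sign when
$S$ is replaced by $\xi S$. So do the two Gauss sums. Thus $a_0=0$,
and the claim follows.

The non-trivial characters of $\{u_S\}$ in $\cW$ are the
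$\psi(-S(x))$, and those in $\cW'$ are the $\psi(-\xi S(x))$,
$x\neq0$. These two sets are disjoint. It follows that $\cW$ and
$\cW'$ are irreducible and non-isomorphic, and $\cF_1=\cW\oplus\cW'$.
The $f_z$ with $z$ algebraic form a subrepresentation. So it is enough
to find one which is not in $\cW'$.

Fix $0\neq s\in V_1$, and use the notation of $\S$\ref{SecEuler} on
$\widetilde Y_0$. The vector $s$ gives a section of $\cN/I$. Where
this section vanishes we have $S(s)^q-S(s)=\Delta(s)=0$. Localizing
the top Chern class to the zero locus, we can write $c_r(\cN/I)$ as a
sum of cycles supported on the loci $S(s)=c$, $c\in\F_q$. Multiply by
a class whose push-forward under $p$ is $1$, e.g., a multiple of the
top Chern class of the relative tangent bundle. Then apply $p_*$ and
take odd parts. We get
$$
e=\sum_{c\in\F_q}z_{s,c},\qquad
z_{s,c}\text{ supported on }S(s)=c.
$$
At a rational point $L_S$ the germ of $z_{s,c}$ is zero if
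$S(s)\neq c$. Hence it is the germ of $e$ if $S(s)=c$. Let $z$ be the
closure in $\widetilde Y$ of $\sum_c\psi(c)z_{s,c}$. Then
$f_z(L_S,o_\st)=\psi(S(s))$, so $f_z\notin\cW'$.
\end{proof}

\begin{rem}\label{remHalves}
The equation $S(s)=c$ says that $L_S$ meets a certain rational
Lagrangian, so it defines a theta divisor. If $r=1$, then on this
divisor $s$ lies in one of the two isotropic lines of $\cN$. These are
the two halves mentioned in the introduction. The proof shows that $z$
can be taken to be a linear combination of the $\Sp(V)$-translates of
the $z_{s,c}$.
\end{rem}

\section{The theta cycle}\label{SecCycle}

We return to the notation of $\S$\ref{SecSht}, and define the
\textit{local degree} $\deg_b$ of a cycle of codimension $r$.

In the even case, let $\cS^\circ$ be the geometric generic fibre of
$\cS$. Since $\cS$ is smooth over $\cO$, a cohomology class on
$\cS^\circ$ specializes to the special fibre. Its local degree is the
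degree of the specialization on $B\to B_b$.

In the curve case, let $\cS^\circ$ be the complement in $\cS$ of the
points $B_b$; it is regular. At $B_b$ the threefold $\cS$ is the cone
$z_0z_1=z_0'z_1'$. The class group of the strict henselization is
$\Z$, generated by the plane $z_0=z_0'=0$, and $\deg_b$ is the class
of a divisor in this group.

\begin{thm}\label{thmMain}
Let $\phi$ be a Schwartz function on $D(\A)$ fixed by $\cK(\fm)$.
Assume that its component at each place $v$ outside $\fm$ is the
characteristic function of $\cD_v$, except that in the curve case
$\phi_\infty$ is the characteristic function of $\fP^2$. Let $\Phi$ be
a finite subset of $G(F)\bs G(\A)/\cK(\fm)$. There is a cycle
$Z_\phi\in\CH^r(\cS^\circ)$ such that
$$
\deg_b Z_\phi=\theta_\phi(b)\qquad\text{for all }b\in\Phi.
$$
\end{thm}

We will obtain $Z_\phi$ from a map to $\widetilde Y$. Let
$(g,h)\in G(\A)$ act on row vectors $w\in D(\A)\oplus D(\A)$ by
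$w\mapsto hwg^{-1}$. This preserves the symplectic form
$$
\langle(x,y),(x',y')\rangle=\Res\,\Tr(x\bar y'-y\bar x')\,dT,
$$
where the bar is the canonical involution. For a large integer $n$,
put $M_1=M_2=\widehat\cD(-n\fm)$, except that in the curve case the
components of $M_1$ and $M_2$ at $\infty$ are $\fP^2$ and $\fP$. The
lattice $M=M_1\oplus M_2$ is $\cK$-stable and isotropic. It is
self-dual away from $\fm$; at $\infty$ this holds because the
annihilator of $\fP^j$ is $\fP^{3-j}$. Put
$$
V=M^\perp/M=V_1\oplus V_2,\qquad V_1=M_2^\perp/M_1,\quad
V_2=M_1^\perp/M_2.
$$
For large $n$ we have $N\geq3r$, and $\phi$ is a function on $V_1$.

The lattices $M\subset M^\perp$ define vector bundles
$W\subset W^\sharp$ of rank $8$ on $C\times\fB$, which are Serre dual
and generically equal to $\mathcal{H}om(E,E')$. Fix a quasi-compact
open substack $\fB^\flat\subset\fB$ containing the image of $\Phi$.
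Take $n$ so large that, on $\fB^\flat$, the twist of $W$ by any
effective divisor of degree at most $r$ has no non-zero sections. By
the residue theorem and Riemann-Roch, $L=H^0(C,W^\sharp)$ is then a
Lagrangian subbundle of $H^0(C,W^\sharp/W)$. Its determinant is
$\lambda:=\det R\Gamma(C,W^\sharp)$. For $b\in G(\A)$ over
$\fB^\flat$, we obtain the rational Lagrangian $L_b\subset V$ which is
the image of $b^{-1}(D\oplus D)\cap M^\perp$.

\begin{lem}\label{lemTheta}
There is a line bundle $\mu$ on $\fB$ with $\mu^2\cong\lambda$. Let
$o_b$ be the marking of $L_b$ by the square of a rational generator of
$\mu_b$. If $n$ is large, there is a constant $c\neq0$ such that
$f_\phi(L_b,o_b)=c\,\theta_\phi(b)$ for all $b\in G(\A)$ over $\Phi$.
\end{lem}
\begin{proof}
If $\det E$ is trivial and $U$ has rank $4$, then by \cite{Deligne}
$$
\det R\Gamma(E^\vee\otimes U)\cong
\det R\Gamma(U)^2\otimes\det R\Gamma(E)^4\otimes
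\det R\Gamma(\cO_C)^{-8}.
$$
In the even case $W^\sharp$ has the form $E^\vee\otimes U$. In the
curve case it is a subsheaf of such a bundle, and the quotient is the
tensor product of a line bundle and the bundle associated with
$\fP/\fP^2$. The Iwahori subgroup of $\SL_2$ acts on $\fP/\fP^2$ with
determinant $1$. So $\lambda$ is a square in both cases.

The group $\cK$ acts on functions on $V_1$ through $\omega$ and
through $\omega_V$. Both actions normalize the Heisenberg action in
the same way, so they differ by a character. This character is trivial
on upper unipotent matrices, hence on each $\SL_2(\cO_v)$. It is
trivial on the norm one units of $\cD_v$, because they act with
determinant $1$ on the graded pieces of $V_1$. In the curve case, the
Iwahori subgroup at $\infty$ acts trivially on $V$ and fixes
$\phi_\infty$. So the two actions agree. Therefore, on each side of
the formula, replacing $b$ by $b\gamma$ with $\gamma\in\cK$ amounts to
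replacing $\phi$ by $\omega(\gamma)\phi$.

A sufficiently negative line bundle is a subbundle of each of the
finitely many $E$ which occur in $\Phi$, with a prescribed fibre at
$\infty$ in the curve case. Hence it is enough to prove the formula,
for all functions $\phi$ on $V_1$, at finitely many elements
\eqref{eqBorel} with the same $a$. For large $n$ these satisfy
$h^{-1}Da\cap M_1=0$, and by duality
$D(\A)=h^{-1}Da^{-1}+M_1^\perp$. Now
$$
b^{-1}(D\oplus D)=\{(h^{-1}xa,\ h^{-1}(xu+y)a^{-1})\ |\ x,y\in D\}.
$$
So $x\mapsto h^{-1}xa$ is a bijection from
$D\cap hM_2^\perp a^{-1}$ to $\pr(L_b)$, and it takes
$\Res\,u\Nr(x)\,dT$ to $Q_{L_b}$. By Riemann-Roch,
$j=\dim(L_b\cap V_2)$ does not depend on $u$ and $h$. Lemma
\ref{lemCell} gives
$f_\phi(L_b,o_\st)=c_j|a|^{-2}\theta_\phi(b)$.

It remains to compare $o_\st$ with $o_b$. Consider the stack of points
of $\fB$ together with an embedding of our fixed line bundle in $E$ as
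above. It is the product of the second factor of $\fB$ and a quotient
of an affine space by a vector group. By Lemma \ref{lemSC}, it is
geometrically connected and has no geometrically non-trivial \'etale
double cover. On this stack $W^\sharp$ is an extension of the bundles
attached to $M_2^\perp$ and $M_1^\perp$, and the structure group acts
trivially on $\det V_1$. Hence Serre duality gives a second square
root of $\lambda$ over $\F_q$, namely the determinant of cohomology of
the bundle attached to $M_1^\perp$. By \eqref{eqSt}, it induces
$o_\st$. The two square roots differ by an \'etale double cover, which
must come from $\F_q$. So $o_b/o_\st$ is constant.
\end{proof}

Let $\cH$ be the stack over $\cO$ of pairs of paths $(E_i)$, $(E_i')$
such that $E_0$ and $E_0'$ have determinant $\cA$. As $q$ is odd, the
line bundle $\cA$ has a square root which is trivial modulo $\varpi$.
Twist $(E_0,E_0')$ by its inverse, and $(E_r,E_r')$ by the inverse of
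its pull-back under $\tau$. This does not change
$\mathcal{H}om(E_i,E_i')$, and it gives maps $p_0,p_r:\cH\to\fB$. They
agree on trivial paths, and $p_r=\tau\circ p_0$ on $\cS$. Write $W_0$,
$W_r$ for the two pull-backs of $W$, and similarly for $L$, $\lambda$
and $\mu$. The bundles $W_0$ and $W_r$, with their forms, are equal
away from the legs. Let $\cH^\circ$ be the geometric generic fibre of
$\cH$ in the even case, and the complement of the pairs of trivial
paths in the curve case.

\begin{lem}\label{lemN}
The sheaf $\cN=W_0/(W_0\cap W_r)$ is a vector bundle of rank $2r$ on
$\cH^\circ$. In the curve case, on the punctured cone
$z_0z_1=z_0'z_1'$ it is a sum of two line bundles, each of which
generates the class group.
\end{lem}
\begin{proof}
Over $K$, the relative position of $W_0$ and $W_r$ at each leg is
$(1,1,0,0,0,0,-1,-1)$. This settles the even case.

In the curve case, every Iwahori orbit of paths meets the chart
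\eqref{eqChart}, so we may work in that chart. As an $\cI$-bimodule,
$W_0$ is $\fP^2\oplus\fP$, and $W_1=(1+Z')W_0(1+Z)^{-1}$. Hence $\cN$
is the sum, for $j=1,2$, of the images of
$$
\fP^j/(1+Z')\fP^{j+1}\longrightarrow\fP^{j-1}/(1+Z')\fP^j,\qquad
w\mapsto w(1+Z)\equiv wZ-Z'w.
$$
The source is free on the products of $\Pi^j$ with the two diagonal
idempotents, and similarly for the target. Up to the order of the
basis vectors, the two matrices are
$$
\begin{pmatrix}z_0&-z_1'\\-z_0'&z_1\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}z_1&-z_1'\\-z_0'&z_0\end{pmatrix}.
$$
Each has rank $1$ away from the vertex, and its first column is a
section of the image whose divisor is a plane.
\end{proof}

We may raise the level, keeping its support, until a level structure
trivializes $W^\sharp/W$. Indeed, the resulting cover of $\cS$ is
finite \'etale, so a cycle with the required local degrees can be
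pushed forward and divided by the degree. We may also replace $\cS$ by
$p_0^{-1}(\fB^\flat)$, since cycles extend by closure. The
trivialization is symplectic because $E$ and $E'$ have the same
determinant. Now $L_0$ and $L_r=\tau L_0$ are families of Lagrangians
in $V$. By the choice of $n$ we have $H^0(C,W_0+W_r)=0$, and this
gives $L_0/(L_0\cap L_r)=\cN$. Thus $L_0$ defines a map $\cS\to Y$,
which sends $\cS^\circ$ to $Y^\circ$ and contracts $B_b$ to the point
$L_b$.

Suppose we have a lift $\cS^\circ\to\widetilde Y$. Then the local
degree at $b$ of the pull-back of a class depends only on its germ at
$L_b$. In the even case, this is because specialization followed by
restriction to $B_b$ factors through the pull-back of $R\iota_*\Ql$ to
$B_b$, which is constant. In the curve case, it is because the class
group of the cone injects into $H^2$ of the punctured strict
henselization.

\begin{lem}\label{lemLift}
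There is a lift $\cS^\circ\to\widetilde Y$ and a constant
$\kappa\neq0$ such that the local degree of $e_{L_b,o_b}$ at $b$ is
$\kappa$ for every $b$.
\end{lem}
\begin{proof}
The residue pairing makes $W_r/(W_0\cap W_r)$ dual to $\cN$, so
$\lambda_r\cong\lambda_0\otimes(\det\cN)^{-2}$. Hence
$\mu_r\otimes\mu_0^{-1}\otimes\det\cN$ defines an \'etale double cover
of $\cH^\circ$. The geometric generic fibre of $\cH$ is an iterated
$\P^1$-bundle over $\fB$, so the cover splits there by Lemma
\ref{lemSC}. In the curve case $\cH^\circ$ has an $\cO$-point, so the
cover splits already over $K$, and then over $\cH^\circ$ by normality.
Fix a section. On $\cS$ we have
$\mu_r\otimes\mu_0^{-1}=(\det L_0)^{(q-1)/2}$, so the section gives
the lift.

Next we show that the local degree is constant. Let $\cU$ be the stack
which classifies the following data: a point of $\cH$ over
$\fB^\flat$; a symplectic identification of $H^0(C,W^\sharp/W)$ with
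$V$ such that $L_0=L_{S_0}$ and $L_r=L_{S_r}$ lie in the big cell; and
generators $\nu_0$, $\nu_r$ of $\mu_0$, $\mu_r$ whose squares lift the
fixed generator of $\det V_1$. It is smooth over $\cH$. Over
$\cH^\circ$, our section and $\nu_r/\nu_0$ orient the quadratic bundle
$(\cN,S_r-S_0)$. Let $e_\cU$ be the Euler class. It changes sign when
one of $\nu_0$, $\nu_r$ does.

The locus in $\cU$ where the paths are trivial and $\nu_0=\nu_r$ is a
bundle with fibre $B$ (resp. a point). Its base is the cover given by
the choice of $\nu_0$ over an open substack of an $\Sp_{2N}$-torsor on
$\fB_k$, and this substack is irreducible. The local degree of $e_\cU$
along the fibres is locally constant, and does not change when both
signs are changed. Hence it is a constant $\kappa$.

Given $b$, we may assume, after translating by $\Sp(V)$, that $L_b$ is
in the big cell. On an \'etale neighbourhood of $B_b$, choose $\nu_0$
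and put $\nu_r=\nu_0^q$. This gives a map to $\cU$, under which
$e_\cU$ and $e$ have the same pull-back. On $B_b$ we have
$\nu_r=\nu_0$ if $\nu_0$ is rational, i.e., if $o_\st=o_b$. Otherwise
$\nu_r=-\nu_0$. In both cases the local degree of $e_{L_b,o_b}$ is
$\kappa$.

It remains to compute $\kappa$. In the curve case $\cN$ is the sum of
its two isotropic lines. By Lemma \ref{lemN} and the Krull-Schmidt
theorem over the henselian local ring, each of them generates the
class group. Thus $\kappa=\pm1$.

In the even case we use a test family. Take $p_0$, $L_0$ and $\nu_0$
constant over $\cO$. Near $\bar x_{2i}$, choose a coordinate $t$,
trivialize the bundles, and replace $E'$ by the Morita equivalent
bundle of rank $2$. Let the parameters of the family be decompositions
$l_1\oplus l_2$ and $l_1'\oplus l_2'$ of the plane into lines, one
pair for each $i$. Near $\bar x_{2i}$ put
$$
E_{2i-1}=(t-x_{2i-1})^{-1}l_1\oplus l_2,\qquad
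E_{2i}=\delta\,l_1\oplus l_2,\qquad
\delta=\frac{t-x_{2i}}{t-x_{2i-1}},
$$
and likewise for $E'$. The parameter space is smooth over $\cO$. Its
special fibre consists of trivial paths and is an affine bundle over
$B$. An \'etale neighbourhood of this fibre maps to $\cU$ with
$\nu_r\equiv\nu_0$, so we can compute $\kappa$ on it.

Near $\bar x_{2i}$ we have
$$
W_0=W^+\oplus W^0\oplus W^-,\qquad
W_r=\delta W^+\oplus W^0\oplus\delta^{-1}W^-,
$$
where $W^+=\Hom(l_2,l_1')^{\oplus2}$ and
$W^-=\Hom(l_1,l_2')^{\oplus2}$ are isotropic and dual to each other.
So $\cN$ extends over $\cO$ as
$\bigoplus_i(W^+|_{x_{2i}}\oplus W^-|_{x_{2i-1}})$, and $L_0$ maps
onto this bundle by the choice of $n$. Up to a constant, the bilinear
form of $S_r-S_0$ is the pairing in $V$ of sections $s\in L_0$ and
$s'\in L_r$. Write $s'=(\delta w^+,w^0,\delta^{-1}w^-)$, and let
$(\ ,\ )$ denote the symplectic form of $W_0$ divided by $dt$. By the
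residue theorem,
$$
\langle s,s'\rangle=-\sum_i(x_{2i}-x_{2i-1})
\left((s^+,w^-)(x_{2i})-(s^-,w^+)(x_{2i-1})\right).
$$
Modulo $\varpi$ we have $\delta=1$ and $w=s'$. Hence
$(S_r-S_0)/\varpi$ is a non-degenerate form on the extension of $\cN$,
and $\bigoplus_iW^+|_{\bar x_{2i}}$ is maximal isotropic for its
reduction. On $\P^1\times\P^1$ the bundle $W^+|_{\bar x_{2i}}$ is
$\cO(-1,-1)^{\oplus2}$, whose second Chern class has degree $2$. Thus
$\kappa=\pm2^{r/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Let $z$ be the cycle given by Theorem \ref{thmToy}. Its germ at $L_b$
is $f_\phi(L_b,o_b)e_{L_b,o_b}$. By Lemmas \ref{lemTheta} and
\ref{lemLift}, its pull-back to $\cS^\circ$ has local degree
$c\kappa\,\theta_\phi(b)$ at $b$. Divide by $c\kappa$.
\end{proof}

\section{Modular curves}

In this section we are in the curve case. Let $J$ and $J'$ be the
Jacobians of the smooth projective curves attached to $\G(\fm)$ and
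$\G'(\fm)$. We recall the following from \cite{GR}. These Jacobians,
and also $J_0(\fr)$ and $J^R$, have split toric reduction at $\infty$.
After tensoring with $\Q$, the character group is the space of
invariant harmonic cochains on $\cT$ with finite support modulo the
group. To obtain the cochain of a character $\alpha$, compose $\alpha$
with the reduction of the Abel-Jacobi map on the component attached to
a vertex $v$. The result is a rational function, whose order at the
node attached to an edge $y$ with origin $v$ is $\alpha(y)$. A
homomorphism $\rho$ between two such Jacobians is determined by the
map $\rho^*$ on character groups.

The quotient of $\SL_2(F_\infty)$ by its Iwahori subgroup is the set
of edges whose origin is at even distance from the standard vertex. By
strong approximation, $b$ is therefore a pair $(g,h)$ of such edges,
taken modulo $\G(\fm)$ and $\G'(\fm)$. The group $\G'(\fm)$ acts
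freely on $\cT$; cf. \cite[Prop. 3.2]{PapTrees}.

\begin{thm}\label{thmCurves}
For $\Phi$ large, the element $\rho_\phi\in\Hom(J,J')\otimes\Ql$
induced by $Z_\phi$ satisfies
$$
(\rho_\phi^*\beta)(g)=\pm\sum_h\theta_\phi(g,h)\beta(h),
$$
where the sign does not depend on $g$ and $\beta$.
\end{thm}
\begin{proof}
Let $\cL$ be a line bundle on $\cS^\circ$, inducing $\rho:J\to J'$.
Let $X_v$ be the component attached to the origin of $g$, and let
$X_v^0$ be the complement of its nodes. The identity component of the
N\'eron model of $J'$ is $\Pic^0(\cX'/\cO)$. Hence, up to a
translation, the reduction on $X_v^0$ of the composite of the
Abel-Jacobi map with $\rho$ is the map $X_v^0\to\Pic(\cX'_k)$ given by
$\cL$.

For each component $X'_{v'}$ of $\cX'_k$, the restriction of $\cL$
extends uniquely to the smooth surface $X_v\times X'_{v'}$. Near the
node $g$ of $X_v$, this extension is pulled back from
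$X'_{v'}\cong\P^1$. The extensions are glued along the curves
$X_v\times\{h\}$ by rational functions $\varphi_h$ on $X_v$. Up to a
constant, the value of the character $\beta$ on our family of line
bundles is $\prod_h\varphi_h^{\beta(h)}$.

The order of $\varphi_h$ at $g$ is additive in $\cL$, and is zero if
$\cL$ extends over the point $(g,h)$. So it is a multiple of
$\deg_{(g,h)}\cL$. To find the multiple, say $X_v$ is $z_1=0$, and
take the divisor $z_0=z_0'=0$. It meets the plane $z_1=z_1'=0$ only at
the vertex, and it meets the plane $z_1=z_0'=0$ transversally along
$z_0=0$. Hence the multiple is $\pm1$, with the same sign for all
$(g,h)$. Therefore
$$
(\rho^*\beta)(g)=\pm\sum_h\beta(h)\deg_{(g,h)}\cL.
$$
By Theorem \ref{thmMain}, the formula holds for all $g$ such that
every $(g,h)$ is in $\Phi$. The characters of $J$ are determined by
their values on a fixed finite set of edges. So $\rho_\phi$ does not
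depend on $\Phi$ once $\Phi$ is large, and the formula holds for all
$g$.
\end{proof}

A cuspidal harmonic cochain $\alpha$ for $\G_0(\fr)$ has a Fourier
expansion \cite{Gekeler}
$$
\alpha\begin{pmatrix}t^i&u\\0&1\end{pmatrix}=q^{2-i}
\sum_{\substack{0\neq m\in A\\\deg m\leq i-2}}
a_m(\alpha)\psi_\infty(mu),
$$
where $\psi_\infty$ is the component of $\psi_\A$ at $\infty$, and
$a_m(\alpha)=a_1(T_m\alpha)$. On $\G$-invariant cochains the Hecke
operators are $(T_m\beta)(y)=\sum\beta(xy)$, where $x$ runs over the
elements of $\La$ with $\Nr(x)A=mA$, modulo $\G$ on the left.

Let $y$ be an edge of $\cT$. Choose the extension $\cD$ of $\La$, and
its splitting at $\infty$, so that $y$ is the standard edge. Take
$\fm=\fr$, and let $\phi$ be the characteristic function of
$\widehat\La\times\fP^2$.

\begin{thm}\label{thmEichler}
A multiple of the image of $Z_\phi$ on $X_0(\fr)\times X^R$ induces a
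Hecke equivariant element $\rho_y\in\Hom_F(J_0(\fr),J^R)\otimes\Q$
such that
$$
a_m(\rho_y^*\beta)=(T_m\beta)(y)\qquad\text{for all }m\text{ and }\beta.
$$
\end{thm}
\begin{proof}
Let $\beta$ be $\G$-invariant and put $\alpha=\rho_\phi^*\beta$. By
Theorem \ref{thmCurves} and \eqref{eqBorel}, with $a=t^j$,
$$
\alpha\begin{pmatrix}t^{2j}&u\\0&1\end{pmatrix}
=\pm q^{-2j}\sum_h\beta(h)
\sum_{\substack{x\in\La\\t^{j-1}h^{-1}x\in\cI}}\psi_\infty(u\Nr(x)).
$$
The term $x=0$ vanishes because $\beta$ is harmonic. Unfold the other
terms, so that $x$ is taken modulo $\G'(\fm)$ and $h$ runs over edges
of $\cT$. Put $m=\Nr(x)$ and $i=2j-2-\deg m$. The edges $h$ which
occur are the $xw^{-1}y$, where $w\in\cI^\times\bs\cI$ and $\det w$
has valuation $i$. There are none if $i<0$. If $i\geq0$, these $w$
form $i+1$ double cosets of diagonal matrices and $i$ double cosets of
antidiagonal matrices. By harmonicity, each double coset of the first
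kind contributes $\beta(xy)$, and each of the second kind contributes
$-\beta(xy)$. The total is $\beta(xy)$. Since $\Nr:\G\to\F_q^\times$
is onto, we find that, up to a non-zero constant,
$$
\alpha\begin{pmatrix}t^{2j}&u\\0&1\end{pmatrix}
=q^{2-2j}\sum_{\substack{0\neq m\in A\\\deg m\leq2j-2}}
(T_m\beta)(y)\,\psi_\infty(mu).
$$
These values determine the harmonic cochain $\alpha$. They show that
$\alpha$ is invariant under the diagonal matrices in $\GL_2(\F_q)$. It
is also invariant under $\G_0(\fr)\cap\SL_2(A)$, because the norm form
of $\La$ has level $\fr$ and square discriminant. So $\alpha$ is
$\G_0(\fr)$-invariant. Hence a multiple $\rho_y$ of the composite
$J_0(\fr)\to J\to J'\to J^R$ has the stated Fourier coefficients.

The formula shows that $\rho_y^*$ commutes with the Hecke operators
and preserves rational cochains. So $\rho_y$ has rational
coefficients. Both Jacobians are semi-stable at all places; see
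\cite{Hausberger} for $J^R$ at $R$. Hence the Galois action on the
homomorphisms between them is everywhere unramified \cite{Ribet75}. It
is trivial at $\infty$, where the tori are split. Since $F=\F_q(T)$,
the action is trivial.
\end{proof}

\begin{cor}\label{corIsog}
Choose finitely many edges $y$ and integers $n_y$ such that
$\sum n_y\beta(y)\neq0$ for every $\G$-invariant Hecke eigencochain
$\beta$. Then a multiple of $\sum n_y\rho_y$ restricts to an isogeny
$J_0(\fr)^{\mathrm{new}}\to J^R$ over $F$.
\end{cor}
\begin{proof}
By the Jacquet-Langlands correspondence and multiplicity one, the
character space of $J^R$ has a basis of eigencochains whose systems of
eigenvalues are distinct and are those of the newforms of level $\fr$.
In particular, the $n_y$ exist. Each basis vector is sent to a
non-zero multiple of the corresponding newform, since $a_1\neq0$.
\end{proof}

\section{Tate classes}

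We turn to the even case. Let $\pi$ be a cuspidal representation of
$\GL_2(\A)$ with central character of finite order, which has a
transfer $\pi'$ to $D^\times(\A)$. Let $\sigma$ be the Galois
representation attached to $\pi$, and put
$$
\sigma^{(r)}=\sigma\boxtimes\sigma^\vee\boxtimes\cdots\boxtimes
\sigma\boxtimes\sigma^\vee.
$$
Fix an idele of non-zero degree on which the central character is
trivial. Let $\Sht$ and $\Sht_D$ be the stacks of all shtukas of level
$\fm$ over a geometric generic point of $C^r$, modulo this idele. The
stack $\Sht_D$ is of finite type, and it is proper if $\#R>r$
\cite{Lau}.

Let $H[\pi]$ and $H_D[\pi']$ be the generalized eigenspaces of the
unramified Hecke operators in $H_c^r(\Sht)$ and $H_c^r(\Sht_D)$. With
a suitable normalization of $\sigma$, the theorem of Lafforgue and Zhu
\cite{LZ} gives
\begin{equation}\label{eqLZ}
H[\pi]=\pi^{\fm}\otimes\sigma^{(r)}(-r/2),\qquad
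H_D[\pi']=\pi'^{\fm}\otimes\sigma^{(r)}(-r/2),
\end{equation}
where the superscript $\fm$ denotes vectors of level $\fm$. (For
non-split groups, \cite{LZ} assumes that the cuspidal cohomology is
finite dimensional. This holds here because $\Sht_D$ is of finite
type.) These spaces are also the localizations of $H_c^r$ at $\pi$,
since the quotient of $H_c^r(\Sht)$ by the cuspidal cohomology is
Eisenstein \cite{Xue}.

A cycle of codimension $r$ on $\Sht\times\Sht_D$ gives a pairing
\begin{equation}\label{eqPair}
H[\pi^\vee]\otimes H_D[\pi']\longrightarrow\Ql(-r).
\end{equation}
We call such a pairing \textit{algebraic}. A \textit{Tate class} is a
pairing \eqref{eqPair} which is invariant under an open subgroup of
the Galois group.

\begin{thm}\label{thmTate}\hfill
\begin{enumerate}
\item For every sufficiently divisible $\fm$ there is a non-zero
algebraic pairing \eqref{eqPair}.
\item If $\sigma$ is irreducible on every open subgroup, then at every
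level all Tate classes \eqref{eqPair} are algebraic.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $f'\in\pi'$ with $f'(1)\neq0$. Choose a level $\fm_0$ as in
$\S$\ref{SecSht} which fixes $f'$, and let $\phi$ be the
characteristic function of $1+\widehat\cD(-\fm_0)$. If $x\in D$,
$h\in D^1(\A)$ and $\phi(h^{-1}x)\neq0$, then $\Nr(x)$ is a constant
congruent to $1$ modulo $\fm_0$, so $\Nr(x)=1$. Hence the theta lift
of $f'$ at $g=1$ is a positive multiple of $f'(1)$. By Theorem
\ref{thmShimizu}, the lift is the restriction of a form in $\pi$. Let
$f\in\pi^\vee$ be the complex conjugate of this form. Then
\begin{equation}\label{eqNonzero}
\int_{G(F)\bs G(\A)}\theta_\phi(g,h)f(g)f'(h)\,dg\,dh\neq0.
\end{equation}

Choose $\fm\geq\fm_0$ which fixes $\phi$ and $f$, and then choose the
legs. In the special fibre of each stack, sum the classes of the loci
of trivial paths with coefficients $f$ (resp. $f'$). The sums are
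finite because cusp forms have compact support modulo the centre. We
get two classes with compact support, and cospecialization sends them
to classes $c(f)$ and $c(f')$ on the geometric generic fibres. Hecke
correspondences away from the legs are finite \'etale and preserve
trivial paths. So $c(f)\in H[\pi^\vee]$ and $c(f')\in H_D[\pi']$.

Apply Theorem \ref{thmMain} with $\Phi$ containing the support of
$f\otimes f'$, and extend $Z_\phi$ by zero to the other components.
Its value on $c(f)\otimes c(f')$ is
$$
\sum_{b=(g,h)}\frac{f(g)f'(h)}{\#\mathrm{Aut}(b)}\deg_bZ_\phi,
$$
which is a non-zero multiple of \eqref{eqNonzero}. The space of cycle
classes does not change under extension of algebraically closed
fields. This proves (1).

In (2), Schur's lemma and \eqref{eqLZ} identify the Tate classes with
the dual of $(\pi^\vee)^{\fm}\otimes\pi'^{\fm}$. This is an
irreducible module over the product of the two Hecke algebras, and the
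algebraic pairings form a submodule. By (1), they form the whole
module when $\fm$ is sufficiently divisible. Pushing forward gives the
result at every level.
\end{proof}

\begin{cor}\label{corTwo}
Suppose $\pi$ has transfers $\pi_1$, $\pi_2$ to two quaternion
algebras $D_1$, $D_2$, and some local component $\pi_v$ is a twist of
the Steinberg representation. Then every Tate class
$H_{D_1}[\pi_1^\vee]\otimes H_{D_2}[\pi_2]\to\Ql(-r)$ is induced by an
algebraic cycle on $\Sht_{D_1}\times\Sht_{D_2}$.
\end{cor}
\begin{proof}
The geometric monodromy group of $\sigma$ contains $\SL_2$. So
$\sigma^{(r)}$ is irreducible and self-dual on small open subgroups of
the geometric Galois group. Blow up a geometric point of $C^r$ all of
whose coordinates lie over $v$. The logarithm of the monodromy of
$\sigma^{(r)}$ along the exceptional divisor is a sum of $r$ non-zero
nilpotent operators, one on each factor, so its $r$-th power is not
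zero. By the local monodromy theorem and \cite{dJ}, $\sigma^{(r)}$
does not occur in the cohomology of any variety of dimension less than
$r$.

For $U$ smooth of dimension $r$, let $\mathsf M(U)$ be the
$\sigma^{(r)}$-isotypic part of the weight $r$ quotient of $H_c^r(U)$.
(This quotient is geometrically semi-simple, being pure.) By the
previous paragraph, $\mathsf M(U)$ does not change when $U$ is
replaced by a dense open subset. Using an alteration, we see that it
is an orthogonal summand of $\mathsf M$ of a smooth projective
variety. So the cup product on $\mathsf M(U)$ is perfect, and a cycle
of dimension $r$ on $U\times U'$ induces a map
$\mathsf M(U)\to\mathsf M(U')$. Components which do not dominate both
factors act by zero. The others are finite flat correspondences over
dense open subsets. Hence a composite of such maps is again induced by
a cycle.

The spaces \eqref{eqLZ} are direct summands of $\mathsf M(\Sht)$ and
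$\mathsf M(\Sht_{D_i})$, cut out by Hecke operators. Take the level of
$\Sht$ so that $H[\pi]\neq0$. By Theorem \ref{thmTate}, applied to
$\pi$ and to $\pi^\vee$, all Galois equivariant maps
$H_{D_1}[\pi_1]\to H[\pi]$ and $H[\pi]\to H_{D_2}[\pi_2]$ are induced
by cycles. Their composites span the Tate classes.
\end{proof}

\begin{rem}
If $\sigma$ has finite image, we prove only part (1) of Theorem
\ref{thmTate}. The construction uses that $q$ is odd, and it works
with rational coefficients. In particular, we do not determine the
kernel of the isogeny in Corollary \ref{corIsog}.
\end{rem}

\end{document}
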